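\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\pf}{\noindent{\bf Proof.}\ \ }
\newcommand{\qed}{{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\par\medbreak}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\vlb}{vlb}
\DeclareMathOperator{\pdisc}{pdisc}
\DeclareMathOperator{\herdisc}{herdisc}
\DeclareMathOperator{\vc}{vc}
\DeclareMathOperator{\RE}{Re}

\begin{document}
\title{Partial Colorings and the Volume Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a conjecture of Dadush, Nikolov, Talwar and Tomczak-Jaegermann:
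in every normed space, Banaszczyk's volume lower bound is equivalent, up to
absolute constants, to the hereditary discrepancy of partial colorings.

The proof bounds the volume of a convex set by a product of the sides of
cubes lying in its coordinate projections. The same method gives a
restricted invertibility principle for convex bodies, a bound on the
hereditary discrepancy by the integral of the shattering dimension, and
Elton's Theorem for complex spaces with the optimal order of both
parameters.
\end{abstract}

\section{Introduction}

Vectors that can always be balanced by signs define a norm whose unit ball
has large volume. Let $u_1,\ldots,u_n$ be vectors in a real normed space
$X$. For $x\in\R^n$ put
$$
\|x\|=\Big\|\sum_{i=1}^n x_iu_i\Big\|_X ,
$$
and let $K$ be the unit ball of this seminorm. The {\em hereditary
discrepancy} of the vectors, $\herdisc$, is the least $h$ such that every
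subset $\s$ of $[n]=\{1,\ldots,n\}$ has a coloring $x\in\{-1,1\}^\s$ with
$\|x\|\le h$. By a rounding argument of Lov\'asz, Spencer and Vesztergombi
\cite{LSV}, the integer translates of $h(K\cap\R^\s)$ then cover $\R^\s$.
Comparing volumes,
\begin{equation}\label{vlb}
\herdisc\ \ge\ \vlb:=\max_{\emptyset\ne\s\subseteq[n]}
\vol(K\cap\R^\s)^{-1/|\s|}.
\end{equation}
Here the volume is computed in $\R^\s$, and sections of infinite volume
contribute zero. This is the {\em volume lower bound} of Banaszczyk
\cite{Ba}. It contains the determinant bound of \cite{LSV}.

The two sides of \eqref{vlb} may differ by a factor of order $\log n$. The
purpose of this paper is to show that the gap disappears when one is asked
to color only half of the vectors. A {\em partial coloring} of $\s$ is a
point $x\in[-1,1]^\s$ with at least $|\s|/2$ coordinates equal to $\pm1$.
It is {\em integral} if the other coordinates are zero. Let $\pdisc$ be the
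least $h$ such that every $\s\subseteq[n]$ has a partial coloring with
$\|x\|\le h$, and define $\pdisc_0$ in the same way with integral partial
colorings.

\begin{theorem}\label{main}
For any vectors $u_1,\ldots,u_n$ in any real normed space,
$$
\frac{\pi}{32}\,\vlb\ \le\ \pdisc\ \le\ \pdisc_0\ \le\ C\cdot\vlb ,
$$
where $C$ is an absolute constant.
\end{theorem}

The main point is the first inequality. It says that volume is an
obstruction already to partial colorings. Together with the last one, it
also shows that fractional coordinates never help by more than a constant
factor.

Partial colorings were introduced by Beck \cite{Be}, and they underlie
Spencer's six standard deviations theorem \cite{Sp}. Gluskin \cite{Gl} and
Giannopoulos \cite{Gi} derived them from measure estimates for convex sets,
and Rothvoss \cite{Ro} made this approach algorithmic. In 2018, Dadush,
Nikolov, Talwar and Tomczak-Jaegermann \cite{DNTT} proved that
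$\pdisc\le C\cdot\vlb$ and $\herdisc\le C\log(2n)\cdot\vlb$ in every norm.
They observed that the logarithm is needed for full colorings, by the three
permutations example of Newman, Neiman and Nikolov \cite{NNN}, and they
conjectured that the volume lower bound is tight for partial ones. For
Euclidean norms the conjecture follows from restricted invertibility
\cite{BT}, see \cite{DNTT}. For general norms, the argument behind
\eqref{vlb} needs a full coloring. Assembling one from integral partial
colorings gives only $\vlb\le C\log(2n)\cdot\pdisc_0$.

We avoid full colorings by passing to the polar body and looking for cubes
in its projections. A {\em cube of side $a$} in $\R^\s$ is a translate of
$[0,a]^\s$, and $P_\s$ denotes the coordinate projection onto $\R^\s$. For a
nonempty compact convex set $L\subset\R^n$ and $1\le k\le n$, let $s_k(L)$
be the largest side of a cube contained in a projection $P_\s L$ with
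$|\s|=k$. Thus $s_1(L)\ge\cdots\ge s_n(L)$. These numbers control the volume
in the way that singular values control a determinant.

\begin{theorem}\label{product}
For every nonempty compact convex set $L\subset\R^n$,
$$
\vol(L)\ \le\ 4^n\prod_{i=1}^n s_{\lceil i/2\rceil}(L).
$$
\end{theorem}

In dual form this gives the restricted invertibility principle for convex
bodies, which was proposed in \cite{DNTT} as a route to the conjecture. We
write $B_1^\s$ for the unit ball of $\ell_1$ in $\R^\s$.

\begin{corollary}\label{RI}
Let $K\subset\R^n$ be a symmetric convex body of volume at most $1$. Then
there is a nonempty set $\s\subseteq[n]$ such that
$$
K\cap\R^\s\ \subseteq\ \frac{16}{\pi}\,|\s|\,B_1^\s .
$$
\end{corollary}

The constant $16/\pi$ cannot be replaced by any number smaller than $1$.

The proof of Theorem \ref{product} counts cubes in all projections at once.
Counting of this kind goes back to Pajor \cite{Pa85}, and was developed for
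real-valued classes by Alon, Ben-David, Cesa-Bianchi and Haussler
\cite{ABCH}, Mendelson and Vershynin \cite{MV}, and Rudelson and Vershynin
\cite{RV}. The closest earlier work is that of Vershynin \cite{V}, who
counted integer cells in the projections of a convex set and deduced a
coordinate version of the volume ratio theorem. Lemma \ref{cubes} below is a
continuous counterpart of his count. His theorem, applied to a coordinate
section of least volume radius, offers another way to Corollary \ref{RI},
with an unspecified constant. We have not seen this connection with
discrepancy noted before. Our proof is direct, and the product form of
Theorem \ref{product} keeps track of all dimensions simultaneously.

This additional information is useful for full colorings. Define the
{\em $\ell_1$-numbers} of the vectors $u_1,\ldots,u_n$ by
$$
t_k=\max_{|\s|=k}\ \min\big\{\|x\|:\ x\in\R^\s,\ \|x\|_1=1\big\},
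\qquad 1\le k\le n .
$$
We will see that all the quantities in Theorem \ref{main} are equivalent to
$\max_k kt_k$, the weak $\ell_1$ norm of this sequence. The hereditary
discrepancy lies between its weak and strong norms.

\begin{theorem}\label{full}
For any vectors $u_1,\ldots,u_n$ in any real normed space,
$$
\max_{k\le n} kt_k\ \le\ \herdisc\ \le\ C\sum_{k=1}^n t_k ,
$$
where $C$ is an absolute constant.
\end{theorem}

Since $\sum_kt_k\le(1+\log n)\max_kkt_k$, this refines the logarithmic upper
bound of \cite{DNTT}.

Our second application concerns complex spaces. Elton \cite{E} proved that
vectors of norm at most $1$ with a large Rademacher average contain a
proportional subset equivalent to the basis of real $\ell_1$. Pajor
\cite{Pa83} extended this to complex scalars. For real scalars, the optimal
dependence on the average was found in \cite{MV}. To carry it over, one has
to pass from real to complex coefficients at a cost that does not depend on
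the norms of the vectors.

\begin{theorem}\label{complex}
There is an absolute constant $c>0$ with the following property. Let
$x_1,\ldots,x_n$ be vectors in a complex normed space, and assume that
$\|\sum_ia_ix_i\|\ge\sum_i|a_i|$ for all real numbers $(a_i)$. Then there is
a set $\s\subseteq[n]$ with $|\s|>n/8$ such that
$$
\Big\|\sum_{i\in\s}z_ix_i\Big\|\ \ge\ c\sum_{i\in\s}|z_i|
\quad\text{for all complex numbers $(z_i)$.}
$$
\end{theorem}

The optimal complex form of Elton's Theorem follows, see Corollary
\ref{elton}. To our knowledge it is new.

Section \ref{s:proof} contains the proofs of Theorems \ref{main} and
\ref{product} and of Corollary \ref{RI}. Theorems \ref{full} and
\ref{complex} are proved in Section \ref{s:appl}. We first outline the main
argument.

Fix a length $a$ and a coordinate direction, and shorten by $a$ every chord
of $L$ in that direction. The volume lost is at most $a$ times the volume of
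the projection along that direction. So $L$ is replaced by two sets, the
shortened one and the projected one. Treating every coordinate in turn, we
obtain a binary tree with $2^n$ leaves. The leaf at which exactly the
coordinates in $\s$ were shortened consists of the corners of the cubes of
side $a$ in $P_\s L$.

If $a$ exceeds $s_{\lfloor n/2\rfloor+1}(L)$, all leaves with $|\s|>n/2$ are
empty. The other leaves lie in projections of at most half the dimension,
and induction gives Theorem \ref{product}. By the reverse Santal\'o
inequality, a section of $K$ of small volume therefore forces a large cube
in a projection of the polar body. Such a cube is a lower $\ell_1$-estimate
on some set $\s$, and no partial coloring of $\s$ can escape it.

\section{The Proof of Theorem \ref{main}}\label{s:proof}

Throughout, $c$ and $C$, with or without indices, are positive absolute
constants. The volume of the one-point space $\R^\emptyset$ is $1$. We will
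use two known inequalities for a symmetric convex body $D\subset\R^k$. The
first is the reverse Santal\'o inequality of Bourgain and Milman \cite{BM},
with the constant of Kuperberg \cite{Ku}:
\begin{equation}\label{kup}
\vol(D)\,\vol(D^\circ)\ \ge\ \frac{\pi^k}{k!}.
\end{equation}
The second is due to Rogers and Shephard \cite{RS}: for every
$\tau\subseteq[k]$,
\begin{equation}\label{rs}
\vol(D\cap\R^\tau)\,\vol(P_{[k]\setminus\tau}D)\ \le\
\binom{k}{|\tau|}\vol(D).
\end{equation}

\subsection*{Counting cubes}

\begin{lemma}\label{cubes}
Let $L\subset\R^n$ be a nonempty compact convex set, and let $a>0$ and
$d\ge0$. Assume that no projection $P_\s L$ with $|\s|>d$ contains a cube of
side $a$. Then
$$
\vol(L)\ \le\ \sum_{|\s|\le d}a^{\,n-|\s|}\vol(P_\s L).
$$
\end{lemma}

\pf Let $A$ be a compact convex set in a coordinate space, let $e_j$ be one
of the basis vectors, and let $A'$ be the projection of $A$ along $e_j$. A
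line parallel to $e_j$ that meets $A$ in a segment of length $\ell$ meets
$A\cap(A-ae_j)$ in a set of length $\max(\ell-a,0)$. Integrating over $A'$,
\begin{equation}\label{split}
\vol(A)\ \le\ a\vol(A')+\vol\big(A\cap(A-ae_j)\big).
\end{equation}

For $0\le j\le n$ and $\s\subseteq[j]$, put $I=\s\cup\{j+1,\ldots,n\}$ and
$$
L_{j,\s}=\big\{y\in\R^I:\ y+[0,a]^\s\subseteq P_IL\big\}.
$$
This set is an intersection of translates of $P_IL$, so it is compact and
convex. Also $L_{0,\emptyset}=L$.

Let $j\ge1$ and $\s\subseteq[j-1]$, and take $A=L_{j-1,\s}$. The projection
of $A$ along $e_j$ is contained in $L_{j,\s}$. Next, a convex set contains
both $y+[0,a]^\s$ and $y+ae_j+[0,a]^\s$ if and only if it contains
$y+[0,a]^{\s\cup\{j\}}$. Hence $A\cap(A-ae_j)=L_{j,\s\cup\{j\}}$, and
\eqref{split} gives
$$
\vol(L_{j-1,\s})\ \le\ a\vol(L_{j,\s})+\vol(L_{j,\s\cup\{j\}}).
$$
Using this for $j=1,\ldots,n$ in turn, we arrive at
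$$
\vol(L)\ \le\ \sum_{\s\subseteq[n]}a^{\,n-|\s|}\vol(L_{n,\s}).
$$
The set $L_{n,\s}$ is contained in $P_\s L$, and by assumption it is empty
when $|\s|>d$.
\qed

\noindent{\bf Proof of Theorem \ref{product}.}\ \ We argue by induction on
$n$, the case $n=0$ being the convention above. Write $s_k=s_k(L)$ and
$d=\lfloor n/2\rfloor$, so that $d<n$. Lemma \ref{cubes} applies with every
$a>s_{d+1}$, and letting $a$ decrease to $s_{d+1}$ we get
$$
\vol(L)\ \le\ \sum_{|\s|\le d}s_{d+1}^{\,n-|\s|}\vol(P_\s L).
$$
Since $s_k(P_\s L)\le s_k$ for $k\le|\s|$, the induction hypothesis gives
$$
\vol(P_\s L)\le4^{|\s|}\prod_{i\le|\s|}s_{\lceil i/2\rceil}.
$$
For every $i\le n$ we have $\lceil i/2\rceil\le d+1$, and so
$s_{d+1}\le s_{\lceil i/2\rceil}$. Therefore
$$
\vol(L)\ \le\ \Big(\sum_{|\s|\le d}4^{|\s|}\Big)
\prod_{i=1}^ns_{\lceil i/2\rceil}
\ \le\ 2^n\cdot4^{n/2}\prod_{i=1}^ns_{\lceil i/2\rceil},
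$$
which is the required bound.
\qed

\noindent{\bf Remark.}\ \ For $0<\e<1$ one also has
$\vol(L)\le(2e/\e)^n\prod_is_{\lceil(1-\e)i\rceil}(L)$. To see this, take
$d=\lceil(1-\e)n\rceil-1$ in the proof and use
$\sum_{l>\e n}\binom nl(\e/2e)^l\le\sum_{l\ge1}2^{-l}=1$.

\subsection*{Passing to the dual}

We return to the vectors $u_1,\ldots,u_n$. We may assume that they span $X$.
Let
\begin{equation}\label{L}
L=\big\{(f(u_1),\ldots,f(u_n)):\ f\in X^*,\ \|f\|\le1\big\}.
\end{equation}
This is a symmetric compact convex set, and
$\|x\|=\max_{y\in L}\langle x,y\rangle$. Thus the support function of
$P_\s L$ is the restriction of $\|\cdot\|$ to $\R^\s$, and $K\cap\R^\s$ is
the polar of $P_\s L$ in $\R^\s$.

If a symmetric convex set contains a cube $Q$, it contains the centered cube
$\frac12(Q-Q)$ of the same side. So $P_\s L$ contains a cube of side $a$ if
and only if $\|x\|\ge\frac a2\|x\|_1$ for all $x\in\R^\s$. Consequently,
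\begin{equation}\label{st}
s_k(L)=2t_k,\qquad 1\le k\le n .
\end{equation}
In particular, the sequence $(t_k)$ is non-increasing.

\begin{proposition}\label{sections}
For every set $\s\subseteq[n]$ of cardinality $j\ge1$,
$$
\frac1{\vol(K\cap\R^\s)}\ \le\ j!\,\Big(\frac8\pi\Big)^j
\prod_{i=1}^jt_{\lceil i/2\rceil}.
$$
\end{proposition}

\pf If the section has infinite volume, there is nothing to prove. Otherwise
it is a symmetric convex body with polar $P_\s L$. By \eqref{kup}, the
left-hand side is at most $j!\,\pi^{-j}\vol(P_\s L)$. Now apply Theorem
\ref{product} to $P_\s L$ and use \eqref{st}.
\qed

\begin{corollary}\label{equiv}
Let $R=\max_kkt_k$. Then
$$
\frac{\pi}{16}\,\vlb\ \le\ R\ \le\ 2e\cdot\vlb .
$$
\end{corollary}

\pf We have $t_{\lceil i/2\rceil}\le2R/i$, so the right-hand side in
Proposition \ref{sections} is at most $(16R/\pi)^j$. This is the first
inequality. For the second, let $t_k>0$ be attained on a set $\s$. Then
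$K\cap\R^\s\subseteq t_k^{-1}B_1^\s$, and
$$
\vol(K\cap\R^\s)\le\frac{(2/t_k)^k}{k!}\le\Big(\frac{2e}{kt_k}\Big)^k .
$$
Hence $\vlb\ge kt_k/2e$.
\qed

\noindent{\bf Proof of Corollary \ref{RI}.}\ \ Let $X$ be $\R^n$ with unit
ball $K$, and let $u_i=e_i$. Then $\vlb\ge1$, so $t_k\ge\pi/(16k)$ for some
$k$ by Corollary \ref{equiv}. If $t_k$ is attained on $\s$, every
$x\in K\cap\R^\s$ satisfies $\|x\|_1\le1/t_k\le16|\s|/\pi$.
\qed

\subsection*{Constructing a partial coloring}

For the upper bounds we use the pigeonhole principle, as in
\cite{Be,Gl,Gi}. The estimate below gives less weight to the
$\ell_1$-numbers of small index, which will matter in Section \ref{s:appl}.

\begin{proposition}\label{partial}
Let $\s\subseteq[n]$ have cardinality $k\ge1$, and put
$$
W_k=\frac1k\max_{i\le k}\,i^2t_i .
$$
Then there is a point $x\in\{-1,0,1\}^\s$ with more than $k/4$ nonzero
coordinates such that $\|x\|\le C_1W_k$.
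\end{proposition}

\pf We may assume that $\|\cdot\|$ is a norm. Indeed, replacing it by
$\|x\|+\e\|x\|_1$ increases each $t_i$ by $\e$. As there are finitely many
candidates for $x$, one can then let $\e\to0$. In particular $W_k>0$.

For $i\le k$ we have $t_{\lceil i/2\rceil}\le4kW_k/i^2$. By Proposition
\ref{sections}, every $\tau\subseteq\s$ of cardinality $j$ satisfies
$$
\frac1{\vol(K\cap\R^\tau)}\ \le\ \frac1{j!}\Big(\frac{32kW_k}{\pi}\Big)^j ,
$$
which is also true for $j=0$. Put $\lambda=27^3\cdot32W_k/\pi$ and
$D=\lambda(K\cap\R^\s)$. Then
\begin{equation}\label{Dtau}
\frac1{\vol(D\cap\R^\tau)}\ \le\ \frac1{j!}\Big(\frac k{27^3}\Big)^j .
\end{equation}

Let $\NN$ be a maximal subset of $\{0,1\}^\s$ in which all distances
$\|y-y'\|$ exceed $2\lambda$. The sets $y+D$, $y\in\NN$, are disjoint and lie
in $D+[0,1]^\s$. Adding the segment $[0,e_i]$ to a convex set increases its
volume by the volume of its projection along $e_i$. Doing this for each
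$i\in\s$, we find that
$$
\vol\big(D+[0,1]^\s\big)=\sum_{\tau\subseteq\s}\vol(P_{\s\setminus\tau}D).
$$
Now \eqref{rs}, \eqref{Dtau} and the bound $\binom kj\le k^j/j!$ give
$$
|\NN|\ \le\ \sum_{\tau\subseteq\s}\frac{\vol(P_{\s\setminus\tau}D)}{\vol(D)}
\ \le\ \sum_{j=0}^k\binom kj^2\frac1{j!}\Big(\frac k{27^3}\Big)^j
\ \le\ \sum_{j=0}^k\Big(\frac{(k/27)^j}{j!}\Big)^3\ \le\ e^{k/9}.
$$

By Hoeffding's inequality, at most $2^ke^{-k/8}$ points of $\{0,1\}^\s$ lie
within Hamming distance $k/4$ of a given point. Since
$e^{k/9}e^{-k/8}<1$, some $y\in\{0,1\}^\s$ differs from every point of $\NN$
in more than $k/4$ coordinates. By the maximality of $\NN$, there is
$y'\in\NN$ with $\|y-y'\|\le2\lambda$. The point $x=y-y'$ has the required
properties.
\qed

\noindent{\bf Proof of Theorem \ref{main}.}\ \ Choose $k$ with $kt_k=R$, and
let $t_k$ be attained on $\s$. Every partial coloring $x$ of $\s$ has
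$\|x\|_1\ge k/2$, so $\|x\|\ge R/2$. By Corollary \ref{equiv},
$$
\pdisc\ \ge\ \frac R2\ \ge\ \frac\pi{32}\,\vlb .
$$
The inequality $\pdisc\le\pdisc_0$ is immediate.

Finally, note that $W_k\le R$ for every $k$. Given a set $\s$, apply
Proposition \ref{partial} three times, each time to the coordinates that are
still zero, stopping if there are none. At most $(3/4)^3|\s|\le|\s|/2$
coordinates remain zero. So the sum of the points obtained is an integral
partial coloring of $\s$. Its norm is at most $3C_1R\le6eC_1\cdot\vlb$.
\qed

\noindent{\bf Remarks.}\ \ 1. The lower bound uses only the $\ell_1$ norm of
the coloring. There is one set $\s$ such that, for every $\theta>0$, each
$x\in\R^\s$ with $\|x\|_1\ge\theta|\s|$ satisfies
$\|x\|\ge\frac\pi{16}\theta\cdot\vlb$. The basis of $\ell_1^n$ shows that the
linear dependence on $\theta$ is of the right order.

2. Consider the norm $\|x\|=\max_I|\sum_{i\in I}x_i|$, where $I$ runs over
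the intervals in $[n]$. In terms of the partial sums $y_0=0,y_1,\ldots,y_n$
of $x$, its unit ball $K$ is given by $\max_iy_i-\min_iy_i\le1$. Splitting
according to the position of the minimum, we see that $\vol(K)=n+1$. Every
section $K\cap\R^\s$ contains the vector of alternating signs on $\s$, whose
$\ell_1$ norm is $|\s|$. The bodies $(n+1)^{-1/n}K$ thus show that the best
constant in Corollary \ref{RI} is at least $1$. We do not know its value.

\section{Applications: Full Colorings and Complex Spaces}\label{s:appl}

We begin with full colorings. They are obtained by repeating Proposition
\ref{partial}, and the weights in $W_k$ ensure that each $\ell_1$-number is
paid for only a bounded number of times.

\medskip
\noindent{\bf Proof of Theorem \ref{full}.}\ \ If $t_k$ is attained on $\s$,
every coloring of $\s$ has norm at least $kt_k$. This is the lower bound.

For the upper bound, fix $\s$ and apply Proposition \ref{partial} repeatedly
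to the uncolored coordinates until none is left. Let $k_0>k_1>\cdots$ be the
cardinalities of the nonempty uncolored sets, so that
$k_{m+1}\le\frac34k_m$. The resulting coloring has norm at most
$C_1\sum_mW_{k_m}$. Since $(t_i)$ is non-increasing,
$i^2t_i\le2\sum_{l\le i}lt_l$, and hence
$W_k\le\frac2k\sum_{l\le k}lt_l$. Therefore
$$
\sum_mW_{k_m}\ \le\ 2\sum_{l=1}^nlt_l\sum_{m:\ k_m\ge l}\frac1{k_m}
\ \le\ 8\sum_{l=1}^nt_l ,
$$
because the inner sum is dominated by the geometric series with first term
$1/l$ and ratio $3/4$.
\qed

These estimates can be restated in terms of the shattering dimension. For
the convex set $L$ in \eqref{L}, the shattering dimension $\vc(L,s)$ is the
largest $k$ with $s_k(L)\ge s$, or zero if there is none (see \cite{MV}). By
\eqref{st},
$$
\sup_{s>0}s\cdot\vc(L,s)=2\max_kkt_k ,\qquad
\int_0^\infty\vc(L,s)\,ds=2\sum_kt_k .
$$

\begin{corollary}
The quantities $\vlb$, $\pdisc$ and $\pdisc_0$ are equivalent, up to
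absolute constants, to $\sup_{s>0}s\cdot\vc(L,s)$. Moreover,
$$
\frac12\,\sup_{s>0}s\cdot\vc(L,s)\ \le\ \herdisc\ \le\
C\int_0^\infty\vc(L,s)\,ds .
$$
\end{corollary}

Both ends can be attained while they differ by a factor of order $\log n$.
For the interval norm of Remark 2, $t_k=1/k$ and $\herdisc=1$. For three
permutations, $\vlb$ is bounded \cite{DNTT}, so $t_k\le C/k$, whereas
$\herdisc$ can be of order $\log n$ \cite{NNN}.

\medskip
We turn to complex spaces. Identify $\C^n$ with $\R^{2n}$, and let $B$ be its
Euclidean unit ball. Let $N(A,D)$ be the least number of translates of $D$
that cover $A$. Milman's theorem (\cite{Mi}, see \cite[Chapter 7]{Pi})
provides, for every symmetric convex body $L\subset\R^k$, a centered
ellipsoid $\EE$ such that $N(L,\EE)$ and $N(\EE,L)$ are at most $M_0^k$,
where $M_0$ is an absolute constant. We need the ellipsoid to respect the
complex structure. This is known, and we include the short argument.

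\begin{lemma}\label{Mell}
Let $L\subset\C^n$ be a convex body with $iL=L$. Then there is an ellipsoid
$\EE$, defined by a Hermitian form, such that $N(L,\EE)\le M^n$ and
$N(\EE,L)\le M^n$. Here $M\ge1$ is an absolute constant.
\end{lemma}

\pf Let $\EE_0=\{z:q(z)\le1\}$ be given by Milman's theorem, and put
$\EE=\{z:q(z)+q(iz)\le8\}$. The form $q(z)+q(iz)$ is invariant under
multiplication by $i$, so it is Hermitian. Moreover,
$$
2\EE_0\cap2i\EE_0\ \subseteq\ \EE\ \subseteq\ 3\EE_0 .
$$
The body $L$ is covered by $M_0^{2n}$ translates of $\EE_0$, and by as many
translates of $i\EE_0$. The intersection of a translate of $\EE_0$ with a
translate of $i\EE_0$ lies in a translate of $2\EE_0\cap2i\EE_0$. Hence
$N(L,\EE)\le M_0^{4n}$. Finally,
$N(\EE,L)\le N(3\EE_0,\EE_0)N(\EE_0,L)\le(7M_0)^{2n}$ by the usual volume
estimate.
\qed

\noindent{\bf Proof of Theorem \ref{complex}.}\ \ We may assume that the
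vectors are linearly independent over $\C$. Otherwise, add $\e\|z\|_1$ to
$\|\sum_iz_ix_i\|$. This preserves the hypothesis, and for small $\e$ it
changes the final constant by a factor of at most $2$. Then
$$
L=\big\{(f(x_1),\ldots,f(x_n)):\ f\text{ complex linear},\ \|f\|\le1\big\}
$$
is a convex body in $\C^n$, invariant under multiplication by scalars of
modulus one. For real coefficients,
$\|\sum_ia_ix_i\|=\max_{w\in L}\sum_ia_i\RE w_i$. So the hypothesis says that
\begin{equation}\label{realcube}
\RE L\ \supseteq\ [-1,1]^n .
\end{equation}
Take $\EE$ from Lemma \ref{Mell}. It has $n$ orthogonal complex axes, with
semi-lengths $\rho_1\ge\cdots\ge\rho_n$. Put $m=\lfloor n/4\rfloor+1$.

We first show that $\rho_m$ is large. Let $H_0$ be the complex span of the
first $m-1$ axes, so that $\EE\subseteq H_0+\rho_mB$. The subspace
$\RE H_0$ of $\R^n$ has dimension at most $\lfloor n/2\rfloor$. Let $Q$ be
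the orthogonal projection of $\R^n$ onto a subspace of dimension
$l=\lceil n/2\rceil$ orthogonal to it. Then $Q(\RE\EE)$ lies in a Euclidean
ball of radius $\rho_m$. By \eqref{realcube}, $M^n$ such balls cover
$Q[-1,1]^n$.

The volume of the zonotope $Q[-1,1]^n$ is $2^l$ times the sum of the absolute
values of the $l\times l$ minors of an $l\times n$ matrix with orthonormal
rows. The squares of these minors add up to $1$, so this volume is at least
$2^l$. Thus
$$
2^l\ \le\ M^n\Big(\frac{2\pi e}{l}\Big)^{l/2}\rho_m^l .
$$
Since $l\ge n/2$, it follows that $\rho_m\ge\rho:=c_1\sqrt n$ for an absolute
constant $c_1\le1$.

Next we find a bounded piece of $L$ with a large projection. Let $H$ be the
complex span of the first $m$ axes, and let $G=\rho B\cap H\subseteq\EE$. Let
$U$ be an $n\times m$ complex matrix whose columns form an orthonormal basis
of $H$. By the Cauchy--Binet formula, some set $S$ of $m$ rows has
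$|\det U_S|^2\ge2^{-n}$. This number is the real Jacobian of the projection
$P_S:H\to\C^S$. The ball $G$ has real dimension $2m\le2n$, so it contains a
cube of side $c_1$ with respect to an orthonormal basis of $H$. Hence
$$
\vol(P_SG)\ \ge\ 2^{-n}c_1^{2m}\ \ge\ (c_1^2/2)^n .
$$
As $G$ is covered by $M^n$ translates of $L$, there is $w\in\C^n$ for which
the compact convex set $V=P_S\big(G\cap(w+L)\big)$ satisfies
\begin{equation}\label{V}
\vol(V)\ \ge\ c_2^n,\qquad c_2=\frac{c_1^2}{2M}.
\end{equation}

Regard $V$ as a subset of $\R^{2m}$. Each of its real coordinate projections
lies in a centered Euclidean ball of radius $\sqrt n$. In any dimension such
a ball has volume at most $e^{\pi n}$, because $e^{-\pi|y|^2}$ has integral
$1$. Put $a=(c_2/8e^\pi)^8<1$. Suppose that no real coordinate projection of
$V$ of dimension greater than $3m/2$ contains a cube of side $a$. Since
$m/2>n/8$, Lemma \ref{cubes} gives
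$$
\vol(V)\ \le\ 2^{2m}e^{\pi n}a^{m/2}\ \le\ (4e^\pi)^na^{n/8}\ =\ (c_2/2)^n ,
$$
which contradicts \eqref{V}.

So there is a cube of side $a$ in a projection of $V$ that omits fewer than
$m/2$ of the $2m$ real coordinates. Let $\s$ be the set of indices in $S$ for
which both the real and the imaginary coordinate are kept. Then
$|\s|>m/2>n/8$, and the projection of $L$ onto $\C^\s$ contains a cube of
side $a$. By symmetry and convexity it contains the centered cube of side
$a$, and hence every $y\in\C^\s$ with $\max_i|y_i|\le a/2$. Therefore
$$
\Big\|\sum_{i\in\s}z_ix_i\Big\|=\max_{y\in L}\Big|\sum_{i\in\s}z_iy_i\Big|
\ \ge\ \frac a2\sum_{i\in\s}|z_i|
$$
for all complex numbers $(z_i)$.
\qed

Let $\e_1,\ldots,\e_n$ be independent uniform random signs.

\begin{corollary}\label{elton}
Let $x_1,\ldots,x_n$ lie in the unit ball of a complex Banach space, and
assume that $\E\|\sum_i\e_ix_i\|\ge\delta n$ for some $\delta>0$. Then there
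is a set $\s\subseteq[n]$ with $|\s|\ge c\delta^2n$ such that
$$
\Big\|\sum_{i\in\s}z_ix_i\Big\|\ \ge\ c\delta\sum_{i\in\s}|z_i|
\quad\text{for all complex numbers $(z_i)$.}
$$
\end{corollary}

\pf Regard the space as a real one. By the theorem of Mendelson and
Vershynin \cite[Theorem 3]{MV}, the hypothesis yields a set $\tau$ with
$|\tau|\ge c_0\delta^2n$ such that
$\|\sum_{i\in\tau}a_ix_i\|\ge c_0\delta\sum_{i\in\tau}|a_i|$ for all real
$(a_i)$. Apply Theorem \ref{complex} to the vectors $x_i/(c_0\delta)$,
$i\in\tau$.
\qed

\noindent{\bf Remark.}\ \ Neither order can be improved, for the same reasons
as in the real case. The vectors $\delta e_i$ in complex $\ell_1^n$ admit no
lower estimate with a constant larger than $\delta$. If instead each basis
vector of $\ell_1^k$ is repeated $r$ times, then $n=kr$ and the average is of
order $n/\sqrt r$, while a linearly independent subset has at most $n/r$
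elements.

\end{document}
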